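\documentclass[12pt]{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}

\begin{document}

\baselineskip=15.5pt

\title[Torelli theorem for spaces of smooth divisors]{Torelli theorem
for the spaces of smooth divisors on a projective manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C34, 14D05, 14D07, 32S60}

\keywords{Discriminant complement, local system, Fourier transform,
Torelli theorem}


\begin{abstract}
Let $X$ be a connected complex projective manifold of dimension
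$n\geq 2$, and let $L=H^{\otimes d}$ be a sufficiently high power of
an ample line bundle. Let $\cU_{X,L}$ be the space of smooth divisors
in the linear system $|L|$. We prove that the complex manifold
$\cU_{X,L}$ determines the pair $(X,L)$. Moreover, a biholomorphism
between two such spaces moves each divisor by an isomorphism of the
ambient manifolds. If $(X,L)$ has finitely many automorphisms, they
account for all the holomorphic automorphisms of $\cU_{X,L}$. The
main step is a description of all irreducible local systems of rank
less than a constant times $d^{2n}$ on the complement of the
discriminant.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a projective manifold can be reconstructed from
the space of its smooth divisors of large degree. That space is the
complement of a hypersurface in a projective space, namely the dual
variety. By biduality, the embedded hypersurface determines the
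manifold. Its complement is a much weaker datum, because an
isomorphism between two hypersurface complements need not extend to
the projective spaces. In fact the complement problem, which asks
whether an irreducible projective hypersurface is determined by its
complement, has a negative answer in general \cite{Bl}, \cite{BPS}.
We solve it for the dual varieties of embeddings of large degree, and
we allow the isomorphism to be merely holomorphic.

Let $X$ be a connected complex projective manifold of dimension
$n\geq 2$. Fix an ample line bundle $H$ on $X$, and put
$L=H^{\otimes d}$. Let
\[
\cU_{X,L}\,\subset\,|L|
\]
be the Zariski open subset parametrizing the smooth divisors. By an
isomorphism $(X,L)\longrightarrow (X',L')$ we mean an isomorphism
$g:X\longrightarrow X'$ such that $g^*L'\cong L$.

Our main result is the following.

\begin{theorem}\label{thm0}
To each pair $(X,H)$ as above one can attach an integer $d_0(X,H)$ so
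that the following holds. Take two such pairs $(X,H)$ and $(X',H')$,
and set $L=H^{\otimes d}$ and $L'=H'^{\otimes d'}$, where
$d\geq d_0(X,H)$ and $d'\geq d_0(X',H')$. Let
\[
\varphi\,:\,\cU_{X,L}\,\longrightarrow\,\cU_{X',L'}
\]
be a biholomorphism. Then for every $D\in\cU_{X,L}$ there is an
isomorphism $g:(X,L)\longrightarrow (X',L')$ with $g(D)=\varphi(D)$.
If ${\rm Aut}(X,L)$ is finite, then $g$ can be chosen independently
of $D$.

In particular, $\cU_{X,L}$ and $\cU_{X',L'}$ are biholomorphic if and
only if $(X,L)$ and $(X',L')$ are isomorphic.
\end{theorem}

For $X=\PP^n$, the theorem says that a holomorphic automorphism of the
space of smooth hypersurfaces of large degree preserves every
projective equivalence class. Here $g$ can depend on $D$; see Remark
\ref{rem.g}.

For $X=\PP^1$ and $d>4$, the last statement is a theorem of Lin
\cite{Li}. Holomorphic maps between configuration spaces of other
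Riemann surfaces were studied by Chen and Salter \cite{CS}. These
works rely on the structure of braid groups. We know of no earlier
result of this kind for general $X$ of higher dimension. The generic
Torelli theorems of Donagi, Green and Voisin \cite{Do}, \cite{Gr},
\cite{Vo} recover a divisor from Hodge theoretic data. Such data are
not given in Theorem \ref{thm0}. Most of our work goes into showing
that suitable variations of Hodge structure are intrinsic to the
complex manifold $\cU_{X,L}$.

Put $V=H^0(X,L)$, and let $\Omega\subset V$ be the set of nonzero
sections $f$ whose divisor $D_f$ is smooth. Let
$C\subset V^*\setminus\{0\}$ be the punctured cone over $X$. For
$f\in\Omega$, the subset $\{\xi\in C\mid f(\xi)=1\}$ is identified
with $X\setminus D_f$. So a local system $\cL$ on $C$ produces a local
system on $\Omega$ with fibers $H^n_c(X\setminus D_f,\cL)$. We show
that all local systems of small rank arise in this way.

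\begin{theorem}\label{thm00}
There is a constant $c=c(X,H)>0$ such that the following holds for all
large $d$. Let $\rho$ be an irreducible complex local system on
$\Omega$ with
\[
1\,<\,{\rm rank}(\rho)\,<\,c\,d^{2n}\,.
\]
Then there is an irreducible local system $\cL$ on $C$ such that the
tensor product of $\rho$ with some local system of rank one embeds,
with constant quotient, in the local system with fibers
$H^n_c(X\setminus D_f,\cL)$.
\end{theorem}

The study of the fundamental groups of these spaces was proposed by
Dolgachev and Libgober \cite{DL}. Theorem \ref{thm00} is a counterpart
of the classifications of small representations of braid groups
\cite{Fo} and of mapping class groups \cite{FH}, \cite{Ko}. It uses no
presentation of the group. We apply it to the cohomology of cyclic
covers, which was introduced into the subject by Carlson and Toledo
\cite{CT}. The last step of the proof of Theorem \ref{thm0} is
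Donagi's method of symmetrizers \cite{Do}, in the setting of
\cite{Gr}.

We have no explicit value for $d_0(X,H)$, and we prove nothing for
small $d$. The role of the assumption $n\geq 2$ is explained in
Remark \ref{rem.n}.

\section{Fundamental group of the space of smooth divisors}\label{sec2}

Throughout, $d$ is assumed to exceed a bound that depends only on
$(X,H)$. This bound will be increased finitely many times, and its
final value is $d_0(X,H)$. To begin with, we assume that $V$ separates
jets of order six at any six distinct points of $X$.

Put $N=\dim V$ and $\Delta=V\setminus\Omega$. The cone $\Delta$ is an
irreducible hypersurface. Its degree $\delta$ is the $n$-th Chern
number of the bundle of first jets of $L$. Let $e$ be the absolute
value of the Euler characteristic of $X\setminus D_f$, where
$f\in\Omega$. Then
\begin{equation}\label{asy}
N\,\sim\,\frac{d^nH^n}{n!}\,,\qquad \delta\,\sim\,(n+1)d^nH^n\,,
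\qquad e\,\sim\,d^nH^n
\end{equation}
as $d\to\infty$.

Put $G=\pi_1(\Omega)$. The meridians of $\Delta$ form a single
conjugacy class, and they generate $G$. We have $H_1(\Omega,\Z)=\Z$,
generated by a meridian, and $H_1(\cU_{X,L},\Z)=\Z/\delta\Z$.

We recall some facts on simple singularities; see \cite{Bri} and
\cite[Chapter 3]{AGV}. A section $f\in V$ will be said to have
\textit{type} $S_1+\cdots+S_k$ if
\begin{itemize}
\item $D_f$ has exactly $k$ singular points, and they are simple
singularities with Dynkin diagrams $S_1,\ldots,S_k$, and
\item $V$ surjects onto the direct sum of their Tjurina algebras.
\end{itemize}
Near such an $f$, the space $V$ is the product of a smooth germ with
the bases of the semiuniversal deformations of the $k$ singularities.
If $B$ is a suitable small neighborhood of $f$, then the \textit{local
group} $\pi_1(B\cap\Omega)$ is the product of the Artin groups of the
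diagrams $S_i$. It has one standard generator for each vertex, and
these generators are meridians. Two of them satisfy
$\gamma\gamma'\gamma=\gamma'\gamma\gamma'$ if the vertices are
adjacent, and they commute otherwise.

Transporting the standard generators along a path to the base point,
we get a tuple of elements of $G$. It will be called a
\textit{standard tuple} of type $S_1+\cdots+S_k$. Every full
subdiagram is the type of a section close to $f$, and the
corresponding subtuple is a standard tuple of that type.

\begin{lemma}\label{lem.codim}
Take distinct points $x_1,\ldots,x_k\in X$, where $1\leq k\leq 4$. Let
$V_1\subset V$ be the space of sections singular at all of them.
Outside a closed cone of codimension at least two, every element of
$V_1$ has type $kA_1$, $(k+1)A_1$ or $A_2+(k-1)A_1$. The general
element has type $kA_1$.
\end{lemma}

\begin{proof}
All the conditions below concern jets of order at most three at no
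more than six points. So those imposed at different points are
independent.

The degeneracy of the Hessian at $x_i$ is one condition. A singularity
at $x_i$ that is neither $A_1$ nor $A_2$ imposes at least two. A
singular point at a given $y\notin\{x_1,\ldots,x_k\}$ imposes $n+1$
conditions, while $y$ has $n$ parameters. Thus an additional singular
point occurs in codimension at least one. An additional degenerate
singular point occurs in codimension at least two. So do two
additional singular points, two degenerate Hessians, and an additional
singular point together with a degenerate Hessian.
\end{proof}

\begin{lemma}\label{lem.many}
There is a section of type $D_4$. There is also a section of type
$mA_4$ with $m\geq c_1d^n$, where $c_1>0$ depends only on $(X,H)$.
\end{lemma}

\begin{proof}
Choose $a$ such that $H^{a}$ is very ample, and put
$s=a\lfloor d/(a(n+8))\rfloor$. Let $Z$ be a transversal intersection
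of $n$ members of $|H^s|$. It consists of $m=s^nH^n$ points. The power
$I_Z^7$ of its ideal sheaf has a resolution whose $i$-th term is a
direct sum of copies of $H^{-(7+i)s}$, where $0\leq i\leq n-1$. Since
$d-(n+6)s$ tends to infinity with $d$, the sheaf $I_Z^7\otimes L$ is
globally generated and has no higher cohomology.

Hence we can prescribe arbitrary jets of order six at all the points
of $Z$. Prescribe the jet of an $A_4$ singularity at each of them. By
Bertini's theorem, a general section with these jets has no other
singular point. It has type $mA_4$.

As $n\geq 2$, we can instead prescribe a $D_4$ singularity at one
point of $Z$ and nonzero values at the others. This gives a section of
type $D_4$.
\end{proof}

\begin{lemma}\label{lem.conj}
Let $\tau$ be one of the types $2A_1$, $4A_1$, $A_2$ and $A_2+2A_1$.
Any two standard tuples of type $\tau$ are simultaneously conjugate
in $G$.
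\end{lemma}

\begin{proof}
Consider the space of all $(f,x_1,\ldots,x_k)$, where $f$ has type
$\tau=S_1+\cdots+S_k$, the singularity at $x_i$ being $S_i$. The jets
of a given simple singularity form one orbit of a connected group.
Since $V$ separates jets, our space is an open subset of a fiber
bundle with irreducible fibers over the ordered configuration space
of $X$. So it is connected.

The pair $(V,\Delta)$ is locally a product along this space. Therefore
any two of the local groups are conjugate in $G$, by an identification
that respects the ordered factors and the meridians. It remains to
compare the generators in each factor. There is nothing to do for
$A_1$. For $A_2$, an automorphism of the braid group on three strings
that acts trivially on the abelianization is inner \cite{DG}.
\end{proof}

Fix $m$ as in Lemma \ref{lem.many}, and fix $c>0$ such that
$c\,d^{2n}\leq\binom{m}{2}$ for all large $d$.

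\begin{proposition}\label{prop.rel}
Let $\rho:G\longrightarrow{\rm GL}(E)$ be an irreducible complex
representation of dimension $R<\binom{m}{2}$. There is a number
$\lambda\in\C^*$ such that the operators
$\nu(\gamma)=\lambda^{-1}\rho(\gamma)-1$, where $\gamma$ is a
meridian, have the following properties:
\begin{enumerate}
\item ${\rm rank}\,\nu(\gamma)\leq R/4$,
\item $\nu_1\nu_2=0$ for every standard tuple $(\gamma_1,\gamma_2)$ of
type $2A_1$, and
\item $\nu_1+\nu_1^2+\nu_1\nu_2\nu_1=0=\nu_2+\nu_2^2+\nu_2\nu_1\nu_2$
for every standard tuple $(\gamma_1,\gamma_2)$ of type $A_2$.
\end{enumerate}
Here $\nu_i=\nu(\gamma_i)$.
\end{proposition}

\begin{proof}
The local group of a section of type $mA_4$ is a product of $m$ braid
groups on five strings. Let $P_1,\ldots,P_m$ be the commutator
subgroups of the factors. They are perfect \cite{GL}. Hence the
augmentation ideal $I_a\subset\C[P_a]$ satisfies $I_a^2=I_a$, and a
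nontrivial irreducible representation of $P_a$ has dimension at least
two.

Consider the composition factors of $E$ as a module over
$P_1\times\cdots\times P_m$. Each is an exterior tensor product. If
exactly $s$ of the groups $P_a$ act nontrivially on it, then its
dimension is at least $2^s\geq\binom{s}{2}$. As $R<\binom{m}{2}$,
there are indices $a\neq b$ such that $P_a$ and $P_b$ do not both act
nontrivially on any composition factor. The submodule $E_0=I_aI_bE$
satisfies $I_aE_0=I_bE_0=E_0$. So both groups act nontrivially on
every simple quotient of $E_0$. It follows that
\[
I_aI_bE\,=\,0\,.
\]

If $\gamma,\gamma'$ are standard generators of the $a$-th braid group,
then $\gamma'\gamma^{-1}\in P_a$. Choose two generators, adjacent or
not, in the $a$-th group, and two nonadjacent generators in the $b$-th
group. Using Lemma \ref{lem.conj} we obtain
\begin{equation}\label{four}
(\rho(\gamma_1)-\rho(\gamma_2))(\rho(\gamma_3)-\rho(\gamma_4))\,=\,0
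\end{equation}
for every standard tuple of type $4A_1$, in any order. The same holds
for every standard tuple of type $A_2+2A_1$, with $\gamma_1,\gamma_2$
belonging to $A_2$.

Next we find $\lambda$. Apply Lemma \ref{lem.codim} with $k=4$, and
let $\Pi\subset V_1$ be a general subspace of dimension two. Every
nonzero element of $\Pi$ has type $4A_1$, $5A_1$ or $A_2+3A_1$. Those
of type $4A_1$ form the complement $\Pi^0$ of finitely many lines. At
a point of $\Pi^0$ we have four commuting local monodromies
$T_1,\ldots,T_4$, one for each $x_i$. Fix one such point, and let
$t_1,\ldots,t_4$ be their eigenvalues on a common eigenvector. By Eqn.
\eqref{four}, $(t_i-t_j)(t_k-t_l)=0$ whenever
$\{i,j,k,l\}=\{1,2,3,4\}$. So at least three of the $t_i$ coincide.
Let $\lambda$ be their common value.

Regard $\rho$ as a local system on $\Omega$. Near any point of
$\Pi^0$, define local subsystems
\[
E_i\,=\,\bigcap_{j\neq i}\ker(T_j-\lambda)\,,\qquad
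E'\,=\,E_1+E_2+E_3+E_4\,.
\]
These definitions agree at neighboring points, and $E'\neq 0$ by the
choice of $\lambda$.

We claim that $E'$ extends to a neighborhood of each nonzero
$p\in\Pi\setminus\Pi^0$, that is, it is invariant under the local
group at $p$. This is clear if $p$ has type $5A_1$, because that group
is abelian. Suppose that $p$ has type $A_2+3A_1$, say with the $A_2$
point at $x_1$. The local group then acts through $S,T_1,\ldots,T_4$,
where $(S,T_1)$ comes from a pair of standard generators for $A_2$.
All the $T_j$ preserve $E'$. The operator $S$ preserves $E_1$, as it
commutes with $T_2,T_3,T_4$. Take $v\in E_2$, and put $w=(S-T_1)v$.
Then $T_3w=T_4w=\lambda w$, and Eqn. \eqref{four} gives $T_2w=T_3w$.
So $w\in E_1$, and $Sv=\lambda v+w\in E'$. The same argument applies
to $E_3$ and $E_4$. This proves the claim.

Since $\Pi^0$ is locally connected at $p$, the extension agrees with
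$E'$ at all nearby points of $\Pi^0$. We have thus obtained a nonzero
local subsystem of $\rho$ over ${\mathcal N}\cap\Omega$, where
${\mathcal N}\subset V$ is a connected neighborhood of the unit sphere
of $\Pi$. Let $\Pi'\subset V$ be a general plane close to $\Pi$. Its
unit sphere $S'$ lies in ${\mathcal N}$. By Zariski's theorem on
general linear sections, the homomorphism
\[
\pi_1(S'\cap\Omega)\,=\,\pi_1(\Pi'\cap\Omega)\,\longrightarrow\,G
\]
is surjective. As $\rho$ is irreducible, we conclude that $E'=E$.

Put $F=\bigcap_j\ker(T_j-\lambda)$. Applying the operators
$T_i-\lambda$, we see that $E/F=\bigoplus_i E_i/F$, and that
$T_i-\lambda$ has rank $\dim E_i/F$. The $T_i$ are conjugate, so (1)
follows. Also, each $E_i$ is annihilated by $T_1-\lambda$ or by
$T_2-\lambda$. In view of Lemma \ref{lem.conj}, this shows that
\begin{equation}\label{kers}
E\,=\,\ker\nu_1+\ker\nu_2
\end{equation}
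for every standard tuple of type $2A_1$. As $\nu_1$ and $\nu_2$
commute, (2) follows.

Finally, take a standard tuple $(\gamma_0,\ldots,\gamma_3)$ of type
$D_4$, with $\gamma_0$ at the central vertex. For $i=1,2,3$, the braid
relation reads
\[
Q_i\,:=\,\nu_0+\nu_0^2+\nu_0\nu_i\nu_0
\,=\,\nu_i+\nu_i^2+\nu_i\nu_0\nu_i\,.
\]
Take distinct $i,j\in\{1,2,3\}$. By (2) and the second expression,
$\nu_jQ_i=Q_j\nu_i=0$. Put $T=1+\nu_0$. The first expression gives
\[
0\,=\,\nu_0\nu_jQ_i\,=\,(Q_j-T\nu_0)(T+\nu_i\nu_0)\,=\,Q_jT-TQ_i\,.
\]
Hence $Q_1T=TQ_3=Q_2T$, and so $Q_1=Q_2$. But $Q_i$ vanishes on
$\ker\nu_i$. By Eqn. \eqref{kers} we get $Q_1=0$. Lemma
\ref{lem.conj} now gives (3).
\end{proof}

These relations will be interpreted below in terms of the
microsupport.

\section{Local systems of small rank}\label{sec3}

A constructible complex on a complex vector space is called
\textit{monodromic} if its cohomology sheaves are locally constant on
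the orbits of $\C^*$. The Fourier transform $\cK^\wedge$ of a
monodromic complex $\cK$ on $V^*$ is obtained by pulling it back to
\[
\{(f,\xi)\in V\times V^*\mid {\rm Re}\,f(\xi)\leq 0\}
\]
and taking the direct image with proper supports to $V$. We use the
following properties; see \cite{Bry} and
\cite[\S 3.7, Theorem 5.5.5, \S 10.3]{KS}.
\begin{itemize}
\item The functor $\cK\longmapsto\cK^\wedge[N]$ is an equivalence
between the categories of monodromic perverse sheaves. Its inverse is
given by a formula of the same kind. On isomorphism classes, it
commutes with Verdier duality.
\item The microsupports of $\cK$ and $\cK^\wedge$ coincide under the
identifications $T^*V^*=V\times V^*=T^*V$.
\end{itemize}

Let $\cL$ be an irreducible local system on $C$. The loop in a fiber
of the $\C^*$--bundle $C\longrightarrow X$ is central, so it acts on
$\cL$ by a scalar $\chi(\cL)$. Let $\cK$ be the intermediate extension
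of $\cL[n+1]$ to $V^*$. Define
\[
\VV(\cL)\,:=\,{\mathcal H}^0(\cK^\wedge)|_\Omega\,.
\]
Let $\kappa$ be the number of cells in a fixed cell decomposition
of $X$.

\begin{lemma}\label{lem.V}
The sheaf $\VV(\cL)$ is a local system, which is irreducible or zero.
It embeds, with constant quotient, in the local system with fibers
$H^n_c(X\setminus D_f,\cL)$. If $\cL$ has rank $r$, then
\[
|{\rm rank}\,\VV(\cL)-re|\,\leq\,2\kappa r\,.
\]
If $\chi(\cL)\neq 1$, then $\VV(\cL)$ has rank $re$, and its fiber at
$f$ is
\[
H^n_c(X\setminus D_f,\cL)\,=\,H^n(X\setminus D_f,\cL)\,.
\]
\end{lemma}

\begin{proof}
Let $p$ and $q$ be the projections of
\begin{equation}\label{univ}
{\mathcal X}\,=\,\{(f,\xi)\in\Omega\times C\mid f(\xi)=1\}
\end{equation}
to $\Omega$ and $C$. The map $p$ is a topological fiber bundle. The
subset of $\Omega\times C$ where ${\rm Re}\,f(\xi)>0$ is the product
of ${\mathcal X}$ with a half plane. So there is a distinguished
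triangle on $\Omega$
\begin{equation}\label{tri}
Rp_!q^*\cL[n-1]\,\longrightarrow\,i^!\cK\otimes\C_\Omega
\,\longrightarrow\,\cK^\wedge|_\Omega
\,\stackrel{+1}{\longrightarrow}\,,
\end{equation}
where $i$ is the inclusion of the origin in $V^*$. Thus
$\cK^\wedge|_\Omega$ has locally constant cohomology. Since
$\cK^\wedge[N]$ is a simple perverse sheaf, this restriction is
concentrated in degree zero, and it is irreducible or zero.

We have $H^j(i^!\cK)=0$ for $j\leq 0$, and
$H^j(i^!\cK)=H^{j+n}(C,\cL)$ for $j>0$. The total dimension of
$H^*(C,\cL)$ is at most $2\kappa r$, and it is zero if
$\chi(\cL)\neq 1$. The cohomology sequence of Eqn. \eqref{tri} now
gives the embedding. The Euler characteristics give the statements on
the rank. If $\chi(\cL)\neq 1$, then the monodromy around $D_f$ is a
scalar different from $1$, so the two kinds of cohomology agree.
\end{proof}

Now let $\rho$ be an irreducible local system on $\Omega$ of rank $R$,
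where $1<R<\binom{m}{2}$. Tensor it with the character of $G$ that
sends a meridian to $\lambda^{-1}$. We may then assume that
$\lambda=1$ in Proposition \ref{prop.rel}. Let $\cP$ be the
intermediate extension of $\rho[N]$ to $V$. It is a simple monodromic
perverse sheaf.

The conormal bundle of $C$ in $V^*$ is
\[
\Lambda\,=\,\{(f,\xi)\in V\times C\mid
f\text{ is singular at the image of }\xi\text{ in }X\}\,.
\]
Its closure is also the conormal variety of $\Delta$. Since $R>1$, the
meridians act nontrivially. Therefore $\overline\Lambda$ is a
component of the microsupport of $\cP$.

\begin{lemma}\label{lem.ss}
The other components of the microsupport of $\cP$ meet $\Lambda$ in a
subset of codimension at least two.
\end{lemma}

\begin{proof}
The zero section $\{\xi=0\}$ is disjoint from $\Lambda$. By Lemma
\ref{lem.codim} with $k=1$, it suffices to show that there is no
further component over a section $f$ of type $A_1$, $2A_1$ or $A_2$.
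This is clear for $A_1$.

In the other two cases, $\cP$ is near $f$, up to a shift, the pullback
of an intersection complex $\cP_0$ on a germ $(\C^2,0)$. We normalize
$\cP_0$ to be equal to $\rho$ off a curve $\Gamma$, which is a node or
an ordinary cusp. We have to show that the cotangent space at $0$ has
multiplicity zero in the characteristic cycle of $\cP_0$. Up to sign,
this multiplicity is the difference between the Euler characteristic
of the stalk at $0$ and that of $\cP_0$ on a small disk in a general
line passing near $0$.

Let $r_0$ be the rank of $\nu(\gamma)$. The disk meets $\Gamma$ in two
points, so the second Euler characteristic is $R-2r_0$.

Let $j$ be the inclusion of $S^3\setminus\Gamma$ in a small sphere
$S^3$. The stalk at $0$ has cohomology $H^k(S^3,j_*\rho)$ in the
degrees $k=0,1$, and none in the other degrees. The group
$H^1(S^3,j_*\rho)$ is the space of cocycles $u$ of the local group
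with $u(\gamma_i)\in{\rm Image}(\nu_i)$ for $i=1,2$, modulo the
coboundaries. Write $u_i=u(\gamma_i)$. The cocycle condition is
$\nu_2u_1=\nu_1u_2$ for a node. For a cusp it is
\[
(1+\nu_1+\nu_1\nu_2)u_1\,=\,(1+\nu_2+\nu_2\nu_1)u_2\,.
\]
In both cases, Proposition \ref{prop.rel} shows that the two sides
vanish for all $u_i\in{\rm Image}(\nu_i)$. So these cocycles form a
space of dimension $2r_0$. If $h=\dim H^0(S^3,j_*\rho)$, then the
coboundaries form a space of dimension $R-h$. The Euler characteristic
of the stalk is therefore
\[
h-(2r_0-(R-h))\,=\,R-2r_0\,,
\]
and the multiplicity is zero.
\end{proof}

The following is a more precise form of Theorem \ref{thm00}. Its proof
is an instance of the principle, due to Kashiwara and Kawai \cite{KK},
that components of a microsupport meeting only in codimension two do
not interact.

\begin{theorem}\label{thm.small}
Let $\rho$ be an irreducible local system on $\Omega$ with
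$1<{\rm rank}(\rho)<\binom{m}{2}$, normalized so that $\lambda=1$.
Then $\rho\cong\VV(\cL)$ for an irreducible local system $\cL$ on $C$.
\end{theorem}

\begin{proof}
Write $\cP=\cK^\wedge[N]$, where $\cK$ is a simple perverse sheaf on
$V^*$. By Lemma \ref{lem.ss}, there is a closed algebraic subset
$Y\subset\Lambda$ of codimension at least two such that the
microsupport of $\cK$ coincides with $\Lambda$ near every point of
$\Lambda\setminus Y$.

Let $k=N-n-1$ be the rank of the vector bundle
$\pi:\Lambda\longrightarrow C$. Put $\mu=\mu_C(\cK)[k]$, where $\mu_C$
is the microlocalization along $C$. This complex on $\Lambda$ has the
following properties:
\begin{itemize}
\item it is perverse \cite[\S 10.3]{KS},
\item $R\pi_!\mu\cong\cK|_C[-k]$ \cite[Theorem 4.3.2]{KS}, and
\item its restriction to $\Lambda\setminus Y$ is ${\mathcal M}[N]$ for
a nonzero local system ${\mathcal M}$. Indeed, at the points of
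$\Lambda\setminus Y$ the complex $\cK$ is microlocally a nonzero
constant complex on $C$ \cite[Proposition 6.6.1]{KS}.
\end{itemize}

Take a general point $\xi\in C$. Then $Y_\xi$ has codimension at least
two in $\Lambda_\xi\cong\C^k$. So $\Lambda_\xi\setminus Y_\xi$ is
simply connected, and
\[
H_c^{k-n-1}(\Lambda_\xi\setminus Y_\xi,\mu)\,=\,
H_c^{2k}(\Lambda_\xi\setminus Y_\xi,{\mathcal M})\,\neq\,0\,.
\]
Suppose that ${\mathcal H}^j(\mu)|_{Y_\xi}$ is nonzero, with support
of dimension $s$. We have $s\leq k-2$. As $\mu$ is perverse and $\xi$
is general, we also have $s\leq -j-n-1$. Hence $j+2s\leq k-n-3$, and
so $H^l_c(Y_\xi,\mu)=0$ for $l>k-n-3$. Consequently,
\[
{\mathcal H}^{-n-1}(\cK)_\xi\,=\,H_c^{k-n-1}(\Lambda_\xi,\mu)
\,\neq\,0\,.
\]

For a simple perverse sheaf, the support of ${\mathcal H}^{-l}$ has
dimension less than $l$, unless $l$ is the dimension of the whole
support. Since $\dim C=n+1$, the support of $\cK$ is $\overline C$. So
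$\cK$ is the intermediate extension of $\cL[n+1]$, where $\cL$ is an
irreducible local system on a dense Zariski open subset of $C$.

Suppose that $\cL$ has nontrivial monodromy around a divisor
$Z\subset C$. Then the conormal variety of $Z$ is a component of the
microsupport. It contains the divisor $\pi^{-1}(Z)$ of $\Lambda$,
which contradicts Lemma \ref{lem.ss}. Hence $\cL$ extends to the
manifold $C$, and $\rho\cong\VV(\cL)$.
\end{proof}

\section{The variations of Hodge structure}\label{sec4}

All the complex variations of Hodge structure below are direct
summands of polarizable integral variations. We need the following
theorem of Deligne \cite[1.12 and 1.13]{De}. On a smooth
quasiprojective variety, the local system underlying such a variation
is semisimple. Each of its irreducible constituents underlies a
subvariation. A polarizable complex variation on an irreducible local
system is unique up to a shift of the Hodge indices.

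The \textit{width} of a variation is the difference between the
largest and the smallest $p$ with ${\rm gr}_F^p\neq 0$.

Let $\Sigma$ be the bundle of differential operators of order at most
one from $L$ to $L$. For $f\in\Omega$, evaluation on $f$ gives an
exact sequence
\begin{equation}\label{atiyah}
0\,\longrightarrow\,T_X(-\log D_f)\,\longrightarrow\,\Sigma
\,\longrightarrow\,L\,\longrightarrow\,0\,.
\end{equation}
Given a line bundle $A$ on $X$ and an integer $k$, define
\begin{equation}\label{jac}
J_k\,=\,H^0(X,\Sigma\otimes A^k)\cdot f\,,\qquad
R_k\,=\,H^0(X,L\otimes A^k)/J_k\,.
\end{equation}
Put $W=H^0(X,A)$. There are multiplication maps
$R_k\otimes W\longrightarrow R_{k+1}$.

\begin{lemma}\label{lem.hodge}
Let $\cL$ be a local system of rank one and finite order on $C$.
\begin{enumerate}
\item If $\chi(\cL)=1$, then $\VV(\cL)$ underlies a variation of width
at most $n-1$.
\item If $\chi(\cL)\neq 1$, then $\VV(\cL)$ underlies a variation with
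Hodge indices in $[0,n]$. There is a number $\beta\in(0,1)$, and for
each $f\in\Omega$ a line bundle $A$ numerically equivalent to
$K_X+\beta L$, such that at $f$
\[
{\rm gr}_F^n\,=\,W\,,\qquad R_1\,\subset\,{\rm gr}_F^{n-1}\,,\qquad
{\rm gr}_F^0\,=\,H^0(X,K_X^2\otimes L\otimes A^{-1})^*\,.
\]
The derivative
$V\otimes{\rm gr}_F^n\longrightarrow{\rm gr}_F^{n-1}$ of the Hodge
filtration is, up to sign, the multiplication map
$V\otimes W\longrightarrow R_1$.
\end{enumerate}
Every number $\beta=j/d$ with $0<j<d$ occurs in {\rm (2)}.
\end{lemma}

\begin{proof}
If $\chi(\cL)=1$, then $\cL$ is pulled back from $X$. Consider the
exact sequence
\[
H^{n-1}(D_f,\cL)\,\longrightarrow\,H^n_c(X\setminus D_f,\cL)
\,\longrightarrow\,H^n(X,\cL)\,.
\]
The last term is constant, while $\VV(\cL)$ is irreducible of rank
greater than one by Lemma \ref{lem.V}. So $\VV(\cL)$ is a constituent
of the first term. This proves (1).

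Suppose that $\chi(\cL)\neq 1$. The variety ${\mathcal X}$ in Eqn.
\eqref{univ} is the complement of the universal divisor in
$\Omega\times X$. The flat bundle $q^*\cL$ extends to a line bundle
with a logarithmic connection whose residue $\alpha$ lies in $(0,1)$.
Let $M^{-1}$ be the restriction of this line bundle to
$\{f\}\times X$. By the residue formula, $M$ is numerically equivalent
to $\alpha L$.

The local system $\VV(\cL)$ is an eigenspace in the cohomology of a
family of cyclic covers of $X$ branched along $D_f$. Its Hodge pieces
are
\[
{\rm gr}_F^p\,=\,H^{n-p}(X,\Omega_X^p(\log D_f)\otimes M^{-1})
\]
(see \cite[\S 3]{EV}). The derivative of the Hodge filtration is the
cup product with the Kodaira--Spencer class of the pair $(X,D_f)$
\cite[\S 1.4]{Ka}. Put $\beta=1-\alpha$ and
$A=K_X\otimes L\otimes M^{-1}$. We get the stated formulas for
${\rm gr}_F^n$ and ${\rm gr}_F^0$, and also
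\[
{\rm gr}_F^{n-1}\,=\,H^1(X,T_X(-\log D_f)\otimes A)\,.
\]
The connecting homomorphism of Eqn. \eqref{atiyah}, tensored with $A$,
embeds $R_1$ in this space. The Kodaira--Spencer map
$V\longrightarrow H^1(X,T_X(-\log D_f))$ is, up to sign, the
connecting homomorphism of Eqn. \eqref{atiyah} itself. This proves
(2).

The complement of the zero section in $H^{-1}$ is a cyclic cover of
$C$ of degree $d$. The nontrivial characters of its Galois group give
all the values $j/d$.
\end{proof}

Put $\epsilon=1/(4n+8)$. A line bundle $A$ on $X$ will be called
\textit{admissible} if it is numerically equivalent to $K_X+\beta L$
with $\epsilon/2\leq\beta\leq 3\epsilon$.

By Eqn. \eqref{asy}, we may assume that $d\geq 1/\epsilon$ and
\begin{equation}\label{num}
\Big|\frac{\delta}{N}-(n+1)!\Big|<1\,,\quad
\Big|\frac{e}{n!\,N}-1\Big|<\frac{1}{10}\,,\quad
20\kappa<n!\,N<\frac12\binom{m}{2}\,.
\end{equation}
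By the Kodaira vanishing theorem and the Riemann--Roch theorem, we may
also assume that
\begin{equation}\label{rr}
\Big|\frac{h^0(X,A)}{N}-\beta^n\Big|\,<\,\frac{\epsilon^n}{4}
\end{equation}
whenever $A$ is numerically equivalent to $K_X+\beta L$ with
$0<\beta\leq 1$.

Take a second pair $(X',L')$, subject to the same assumptions. The
objects attached to it will carry a prime.

\begin{proposition}\label{prop.ivhs}
Let $\varphi:\cU_{X,L}\longrightarrow\cU_{X',L'}$ be a biholomorphism.
Then $n=n'$. Take $f\in\Omega$ and $f'\in\Omega'$ with
$\varphi(D_f)=D_{f'}$. There are admissible line bundles $A$ and $A'$,
and linear isomorphisms $V\cong V'$ and $W\cong W'$, that identify the
kernels of the multiplication maps
\[
V\otimes W\,\longrightarrow\,R_1\qquad\text{and}\qquad
V'\otimes W'\,\longrightarrow\,R'_1\,.
\]
\end{proposition}

\begin{proof}
Comparing the dimensions and the first homology groups, we get $N=N'$
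and $\delta=\delta'$. So $n=n'$ by Eqn. \eqref{num}.

We first lift $\varphi$ to the cones. The torsion subgroup of
$H^2(\cU_{X,L},\Z)$ is generated by $c_1(\cO(-1))$. Indeed, this class
is killed by $\delta$, and by the Gysin sequence the quotient by it
embeds in the torsionfree group $H^2(\Omega,\Z)$. On the Stein
manifold $\cU_{X,L}$, a holomorphic line bundle is determined by its
Chern class. Hence $\varphi^*\cO(-1)\cong\cO(-l)$ for some $l\geq 1$.
Taking $l$-th powers in the fibers, we obtain a finite holomorphic
covering map
\[
\Phi\,:\,\Omega\,\longrightarrow\,\Omega'
\]
over $\varphi$. After multiplying by a constant, we have $\Phi(f)=f'$.

Choose $\cL'$ on $C'$ as in Lemma \ref{lem.hodge}(2), with
$\epsilon\leq\beta'\leq 2\epsilon$. By Eqn. \eqref{rr}, both
${\rm gr}_F^n$ and ${\rm gr}_F^0$ are nonzero. So $\VV(\cL')$ has
width $n$. Put $\rho_0=\Phi^*\VV(\cL')$. The group $\pi_1(\Omega')$ is
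generated by the image of $G$ and the central loop given by the action
of $\C^*$. Hence $\rho_0$ is irreducible. Its rank $e'$ lies strictly
between $1$ and $\binom{m}{2}$, by Eqn. \eqref{num}.

Let $\lambda$ be attached to $\rho_0$ by Proposition \ref{prop.rel},
and let $\rho$ be the normalized twist of $\rho_0$. By Theorem
\ref{thm.small}, we have $\rho\cong\VV(\cL)$ for some $\cL$, say of
rank $r$. Lemma \ref{lem.V} gives $r(e-2\kappa)\leq e'$. By Eqn.
\eqref{num}, this forces $r=1$.

We will show that $\lambda$ and $\cL$ have finite order. Let $\sigma$
be any field automorphism of $\C$. The local system
$\rho_0^\sigma=\Phi^*\VV(\cL'^\sigma)$ has a flat nondegenerate
Hermitian form, given by the polarization. By Proposition
\ref{prop.rel}(1), the $\sigma(\lambda)$--eigenspace of a meridian is
too large to be isotropic. So $|\sigma(\lambda)|=1$. Moreover,
$\rho_0$ is defined over the ring of integers of a cyclotomic field,
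so $\lambda$ is an algebraic integer. By Kronecker's theorem,
$\lambda$ is a root of unity.

It follows that $\rho$ is also defined over such a ring, and that each
$\rho^\sigma$ is isomorphic to its conjugate dual. Now $\cL$ is
recovered from $\rho$ by forming the intersection complex, applying
the inverse Fourier transform, and restricting to $C$. These
operations make sense over the ring of integers. Over $\C$, they
commute with duality and with automorphisms of the coefficients.
Therefore the monodromies of $\cL$ are algebraic integers, and every
$\cL^\sigma$ is unitary. By Kronecker's theorem again, $\cL$ has
finite order.

The irreducible local system $\rho$ now underlies two variations. The
first is the pullback of $\VV(\cL')$, tensored with a local system of
rank one and finite order. The second is the one on $\VV(\cL)$ given
by Lemma \ref{lem.hodge}. By Deligne's theorem, they agree up to a
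shift. The first has width $n$. Hence $\chi(\cL)\neq 1$, and the shift
is zero.

Comparing the two variations at $f$, we get an isomorphism
$W\cong W'$. By Lemma \ref{lem.hodge}(2), this isomorphism and
${\rm d}\Phi_f:V\longrightarrow V'$ identify the two kernels. Finally,
Eqn. \eqref{rr} gives $|\beta^n-\beta'^n|<\epsilon^n/2$. So $A$ is
admissible, as is $A'$.
\end{proof}

It remains to recover the geometry from the multiplication map.

\section{Reconstruction of the polarized manifold}\label{sec5}

Fujita's vanishing theorem \cite[Theorem 1.4.35]{La} says that for a
coherent sheaf ${\mathcal F}$ there is an integer $t_0$ such that
${\mathcal F}\otimes H^t\otimes Q$ has no higher cohomology for
$t\geq t_0$ and any nef line bundle $Q$. The bundle $\Sigma$ is an
extension of $T_X$ by $\cO_X$, and $3\epsilon(n+2)<1$. So, using Serre
duality and Castelnuovo--Mumford regularity, we may assume that the
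following hold for every admissible $A$:
\begin{enumerate}
\item[(a)] $A$ and $L\otimes A^{-1}$ are very ample,
\item[(b)] $H^i(X,\Sigma\otimes A^{-k})=0$ for $i=0,1$ and $k=1,2$,
\item[(c)] $H^{j-1}(X,\bigwedge^{j+1}\Sigma\otimes A^2\otimes
L^{-j})=0$ for $1\leq j\leq n$, and
\item[(d)] $H^i(X,L\otimes A^{-k})=0$ for $i>0$ and
$0\leq k\leq n+2$.
\end{enumerate}
This is the last condition imposed on $d$.

Fix $f\in\Omega$ and an admissible $A$, and use the notation of Eqn.
\eqref{jac}. By (b), we have $J_{-1}=J_{-2}=0$. The next lemma is a
version of the symmetrizer lemma of \cite{Do} and \cite{Gr}.

\begin{lemma}\label{lem.sym}
Let $k$ be $0$ or $-1$.
\begin{enumerate}
\item If $v\in R_k$ and $v\cdot W=0$ in $R_{k+1}$, then $v=0$.
\item Multiplication identifies $R_{k-1}$ with the space of linear
maps $P:W\longrightarrow R_k$ such that $P(a)b=P(b)a$ in $R_{k+1}$ for
all $a,b\in W$.
\end{enumerate}
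\end{lemma}

\begin{proof}
The Koszul complex of the surjection in Eqn. \eqref{atiyah} resolves
$T_X(-\log D_f)$ by the bundles $\bigwedge^{j+1}\Sigma\otimes L^{-j}$,
where $1\leq j\leq n$. By (c), the bundle $T_X(-\log D_f)\otimes A^2$
has no nonzero section. Hence the evaluation map
\begin{equation}\label{inj}
H^0(X,\Sigma\otimes A^l)\,\longrightarrow\,J_l
\end{equation}
is an isomorphism for all $l\leq 2$. Also, since $W$ generates $A$,
the Koszul complex
\begin{equation}\label{kos}
0\to{\mathcal E}\to W^*\otimes{\mathcal E}\otimes A\to
{\textstyle\bigwedge^2}W^*\otimes{\mathcal E}\otimes A^2\to
{\textstyle\bigwedge^3}W^*\otimes{\mathcal E}\otimes A^3
\end{equation}
is exact for any vector bundle ${\mathcal E}$.

We prove (1) for every $k\leq 0$. Lift $v$ to a section, and write
$va=\eta(a)f$ with $\eta(a)\in H^0(X,\Sigma\otimes A^{k+1})$. By Eqn.
\eqref{inj}, the map $\eta$ is linear and $\eta(a)b=\eta(b)a$. By Eqn.
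\eqref{kos}, there is a section $\zeta$ of $\Sigma\otimes A^k$ with
$\eta(a)=a\zeta$ for all $a$. Thus $v=\zeta f\in J_k$.

This also gives the injectivity in (2). For the surjectivity, lift $P$
to a linear map with values in $H^0(X,L\otimes A^k)$, and write
\[
P(a)b-P(b)a\,=\,\eta(a,b)f\,,\qquad
\eta\,\in\,{\textstyle\bigwedge^2}W^*\otimes
H^0(X,\Sigma\otimes A^{k+1})\,.
\]
By Eqn. \eqref{inj} with $l=k+2$, the element $\eta$ is a cocycle of
the complex in Eqn. \eqref{kos} for
${\mathcal E}=\Sigma\otimes A^{k-1}$. By (b), we have
$H^1(X,{\mathcal E})=0$. So there is a linear map
$\zeta:W\longrightarrow H^0(X,\Sigma\otimes A^k)$ with
$\eta(a,b)=b\zeta(a)-a\zeta(b)$. Replace $P(a)$ by $P(a)-\zeta(a)f$.
Then $P(a)b=P(b)a$ as sections. By Eqn. \eqref{kos}, the map $P$ is
multiplication by a section of $L\otimes A^{k-1}$.
\end{proof}

For $x\in X$, let $W_x\subset W$ be the hyperplane of sections
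vanishing at $x$.

\begin{lemma}\label{lem.mult}
We have $W\cdot R_{-1}=V$. Let $W_0\subset W$ be a hyperplane. If
$W_0=W_x$, then $W_0\cdot R_{-2}$ is the hyperplane of sections in
$R_{-1}$ vanishing at $x$. If $W_0$ is not of this form, then
$W_0\cdot R_{-2}=R_{-1}$.
\end{lemma}

\begin{proof}
By (a), the image of $W_0\otimes A^{-1}\longrightarrow\cO_X$ is the
ideal sheaf of $x$ in the first case, and it is $\cO_X$ in the second.
Denote this image by $I$. Consider the Koszul complex
\[
\cdots\to{\textstyle\bigwedge^2}W_0\otimes L\otimes A^{-3}\to
W_0\otimes L\otimes A^{-2}\to I\otimes L\otimes A^{-1}\to 0\,.
\]
It is exact outside at most one point, and its last map is surjective.
By (d), we have $H^i(X,L\otimes A^{-i-2})=0$ for $1\leq i\leq n$.
Hence the last map is surjective on global sections (see
\cite[Appendix B.1]{La}). The first assertion follows in the same way
from the Koszul complex of
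$W\otimes L\otimes A^{-1}\longrightarrow L$.
\end{proof}

We can now prove Theorem \ref{thm0}, which we restate.

\begin{theorem}\label{thm1}
Assume that $d\geq d_0(X,H)$ and $d'\geq d_0(X',H')$. Let
$\varphi:\cU_{X,L}\longrightarrow\cU_{X',L'}$ be a biholomorphism. For
every $D\in\cU_{X,L}$ there is an isomorphism
$g:(X,L)\longrightarrow(X',L')$ with $g(D)=\varphi(D)$. If
${\rm Aut}(X,L)$ is finite, then a single $g$ works for all $D$.
\end{theorem}

\begin{proof}
Write $D=D_f$ and $\varphi(D)=D_{f'}$, and take the isomorphisms given
by Proposition \ref{prop.ivhs}. By Lemma \ref{lem.sym}(1), the
subspace $J_0\subset V$ is the annihilator of $W$. So we get an
isomorphism $R_0\cong R'_0$. Applying Lemma \ref{lem.sym}(2) twice, we
get isomorphisms $R_{-1}\cong R'_{-1}$ and $R_{-2}\cong R'_{-2}$.
Together with $W\cong W'$, they are compatible with the multiplication
maps
\[
R_{-2}\otimes W\,\longrightarrow\,R_{-1}\,,\qquad
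R_{-1}\otimes W\,\longrightarrow\,R_0\,.
\]

By Lemma \ref{lem.mult}, the first of these maps determines the image
of $X$ in the projective space of hyperplanes of $W$. Therefore the
isomorphism $W\cong W'$ is induced by an isomorphism
$g:X\longrightarrow X'$ together with an isomorphism $g^*A'\cong A$.
By the same lemma, the isomorphism $R_{-1}\cong R'_{-1}$ takes the
sections vanishing at $x$ to those vanishing at $g(x)$. So it is
induced by an isomorphism
\[
g^*(L'\otimes A'^{-1})\,\cong\,L\otimes A^{-1}\,.
\]
The tensor product of these is an isomorphism $g^*L'\cong L$. The
resulting map $g^*:V'\longrightarrow V$ is compatible with the
surjections from $R'_{-1}\otimes W'$ and $R_{-1}\otimes W$. The
kernels of the maps from these two spaces to $R'_0$ and $R_0$
correspond to each other. Hence $g^*J'_0=J_0$.

Let ${\mathcal G}$ be the algebraic group of automorphisms of the line
bundle $L$ that cover an automorphism of $X$. Its Lie algebra is
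${\mathfrak g}=H^0(X,\Sigma)$, and it contains the scalars. Putting
$f_1=g^*f'$, we have shown that
\[
{\mathfrak g}f\,=\,{\mathfrak g}f_1\,=\,J_0\,.
\]
We finish with the argument used in \cite{Do}. Put $f_t=(1-t)f+tf_1$.
Then ${\mathfrak g}f_t\subset J_0$ for all $t\in\C$. Equality holds on
the complement of a finite set, which is connected and contains $0$
and $1$. The derivative $f_1-f$ lies in $J_0$. So over this complement
the curve $f_t$ is tangent to the orbits of ${\mathcal G}$, and these
orbits have constant dimension. By Mather's lemma
\cite[Lemma 3.1]{Ma}, the curve lies in a single orbit. After
composing $g$ with an automorphism of $(X,L)$, we therefore have
$g(D)=\varphi(D)$.

Suppose that ${\rm Aut}(X,L)$ is finite. Then the connected manifold
$\cU_{X,L}$ is covered by the finitely many closed analytic subsets
$\{D\mid g(D)=\varphi(D)\}$. One of them must be the whole manifold.
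\end{proof}

\begin{remark}\label{rem.g}
{\rm The finiteness assumption in the last assertion cannot be
dropped. Take $X=\PP^n$, a nonzero nilpotent matrix $\eta$ of size
$n+1$, and a nonconstant ${\rm PGL}(n+1,\C)$--invariant regular
function $h$ on $\cU_{X,L}$. Then
\[
D\,\longmapsto\,\exp(h(D)\eta)(D)
\]
is an algebraic automorphism of $\cU_{X,L}$. A general $D$ has trivial
stabilizer, so this map is not induced by a single projective
transformation.}
\end{remark}

\begin{remark}\label{rem.n}
{\rm The assumption $n\geq 2$ was used in condition (b) above, and to
produce a singularity of type $D_4$ in Lemma \ref{lem.many}. The
second use is essential to the argument. For braid groups, relation
(2) of Proposition \ref{prop.rel} does not imply relation (3), as the
representation of Tong, Yang and Ma \cite{TYM} shows.}
\end{remark}

\end{document}
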